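\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\ta}{t_{\mathrm a}}
\newcommand{\sk}{\mathsf k}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sM}{\mathsf M}

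\title[A Lagrangian proof of singularity formation]{A Short Lagrangian Proof of Singularity Formation\\ for the Three-Dimensional Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short, self-contained proof of the theorem of Alp\"oge, Buckmaster and Coiculescu that a smooth periodic solution of the three-dimensional Euler equations can blow up in finite time at a single point, with bounded velocity. We add Craik--Criminale waves to the particle trajectories instead of the velocity field. The equations are then polynomial, and one Picard iteration supplies all the corrections to a wave.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An ideal fluid can be described by its velocity field or by the trajectories of its particles. Both descriptions date from the eighteenth century, but it was shown only in 2026 that a smooth three-dimensional motion, with no boundary and no force, can become singular. The purpose of this paper is to obtain a short proof of this fact from the second description.

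We work on $\T=\R^3/\mathbb Z^3$, identified with the unit cube centered at the origin, where the Euler equations read
\begin{equation}\label{eq:euler}
 \partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \diver u=0 .
\end{equation}
A smooth divergence-free initial velocity determines a unique maximal smooth solution~\cite{EM}. If its lifespan is finite, the maximum of the vorticity is not integrable in time~\cite{BKM}.

Singularities were constructed by Elgindi~\cite{Elgindi} from $C^{1,\alpha}$ data, and by Chen and Hou~\cite{ChenHou} from smooth data in a domain with boundary. C\'ordoba, Mart\'inez-Zoroa and Zheng~\cite{CMZ,CMZZ} developed cascades in which each scale amplifies the next, and Alp\"oge and Buckmaster~\cite{AB} used such a cascade to obtain blow-up with a smooth force. Unforced blow-up from smooth data on $\R^3$ is due to OpenAI~\cite{OpenAI}; see the exposition by Zheng~\cite{Zheng}. An axisymmetric example was recently given by Shao, Wei and Zhang~\cite{SWZ}. On the torus, Alp\"oge, Buckmaster and Coiculescu~\cite{ABC} proved the following theorem, which also describes the solution at the singular time.

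\begin{theorem}\label{thm:main}
For some odd divergence-free $u_0\in C^\infty(\T;\R^3)$, the maximal classical solution $u$ of \eqref{eq:euler} has a finite lifespan $T_*>0$, is smooth and odd on $[0,T_*)\times\T$, and satisfies
\begin{gather*}
 \int_0^{T_*}\|\nabla u(t)\|_{L^\infty}\dd t=\infty,\qquad
 \int_0^{T_*}\|\curl u(t)\|_{L^\infty}\dd t=\infty,\\
 \sup_{0\le t<T_*}\|u(t)\|_{L^\infty}<\infty,\qquad
 \lim_{t\uparrow T_*}|\curl u(t,0)|=\infty .
\end{gather*}
As $t\uparrow T_*$, the fields $u(t)$ and $\partial_tu(t)$ converge in $C^m(K)$ for all $m\ge0$ and all compact $K\subset\T\setminus\{0\}$.
\end{theorem}

\begin{remark}
In our proof $T_*=1$, the integral $\int_0^1|\curl u(t,0)|\dd t$ already diverges, and $\nabla p$ stays bounded. Apart from textbook analysis, the proof uses only the uniqueness of classical solutions.
\end{remark}

\subsection{Waves added to trajectories}
Let $X(t,a)$ be the position of the particle with label $a$, and let $F=\nabla_aX$. For vector fields we write $f\equiv g$ if $f-g$ is, at each time, the gradient of a periodic function. The Euler equations become
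\begin{equation}\label{eq:lagr}
 F^TX_{tt}\equiv0,\qquad \det F=1 .
\end{equation}
For a solution, $F_tF^{-1}$ is the velocity gradient and $-F_{tt}F^{-1}$ is the pressure Hessian, both evaluated along trajectories.

Take a constant vector $k$, a path $\zeta(t)$ orthogonal to $k$, and a periodic function $\phi$. If we add $\lambda^{-1}\phi(\lambda k\cdot a)F\zeta$ to $X$, with $\lambda$ large, then to leading order $F$ is replaced by
\[
 \widehat F=F(I+\beta\,\zeta\otimes k),\qquad \beta=\phi'(\lambda k\cdot a).
\]
The second factor has the inverse $I-\beta\,\zeta\otimes k$, whose transpose fixes $k$. Hence, for any $\beta$ independent of time and with $\kappa=F^{-T}k$,
\begin{equation}\label{eq:laminate}
 \widehat F_t\widehat F^{-1}=F_tF^{-1}+\beta\,F\zeta'\otimes\kappa,\qquad
 \widehat F_{tt}\widehat F^{-1}=F_{tt}F^{-1}+\beta\,(F\zeta''+2F_t\zeta')\otimes\kappa .
\end{equation}
A Hessian is symmetric, so we need $F\zeta''+2F_t\zeta'=\varpi\kappa$ for a scalar $\varpi$. In terms of $b=F\zeta'$ this is the equation of Craik and Criminale~\cite{CC}. The wave thus adds the shear $\beta\,b\otimes\kappa$ to the velocity gradient, and subtracts $\beta\varpi\,\kappa\otimes\kappa$ from the pressure Hessian. The shear amplifies the next wave. If $\varpi>0$ and $\phi'$ is almost nonnegative, the largest eigenvalue of the Hessian hardly increases.

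\subsection{Correcting a wave}
We localize each wave near the origin and correct it by a mean displacement and an oscillatory one. The oscillatory correction solves an ordinary differential equation at each label, forward in time, and grows no faster than the wave. The mean correction solves a boundary value problem in time, which is coercive because the pressure Hessian is bounded above.

With $\delta=\lambda^{-1/2}$, we give the mean the amplitude $\delta$ and the oscillation the amplitude $\delta^2$. Then \eqref{eq:lagr} takes the form
\[
 \mathcal AW+\delta\,\cN(W)=0,
\]
where $\mathcal A$ consists of the two decoupled linear problems and $\cN$ is a polynomial in $W$ and its derivatives. Picard iteration loses derivatives. In a Gevrey class it can nevertheless be run long enough to leave a negligible error, which the mean of the next step removes.

\subsection{Comparison with earlier proofs}
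The shortest earlier proof that we know is that of~\cite{ABC}. We keep its mechanism and dispense with most of its technical apparatus.
\begin{enumerate}[leftmargin=*]
\item The new flow map is a sum. Its deformation and pressure Hessian are read off from \eqref{eq:laminate}. No vector field has to be integrated, and no quantitative estimates for compositions or for the pressure are needed.
\item One iteration replaces the expansion by levels and its divergence corrections. There is no frequency truncation and no increasing sequence of derivative orders.
\item The boundary value problem is solved in $L^2$ by the Lax--Milgram theorem, without H\"older estimates for singular integrals.
\item Every step takes place on $[0,1]$, with no stopping times. The amplitude equation is reduced to a small perturbation of $w_1'=w_2$, $w_2'=w_1$, and positivity gives both the gain and the bound on the propagator.
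\end{enumerate}

Section~\ref{sec:waves} treats the ordinary differential equations at the origin. Sections~\ref{sec:local} and~\ref{sec:mean} solve the two linear problems, and Section~\ref{sec:step} carries out one step. The induction is in Section~\ref{sec:induction} and the passage to the limit in Section~\ref{sec:limit}.

\subsection*{Conventions}
We write $(\nabla f)_{ij}=\partial_jf_i$ and $b\otimes\kappa=b\kappa^T$. Matrices carry the operator norm, and inequalities between them refer to quadratic forms. The vector $\omega(A)$ is defined by $(A-A^T)v=\omega(A)\times v$, so that $\omega(\nabla u)=\curl u$ and $\omega(b\otimes\kappa)=\kappa\times b$. The orthogonal projection of $L^2(\T;\R^3)$ onto the divergence-free fields is $\PP$. Every constant or exponent $C$ is absolute and may change from line to line.

\subsection{Choice of scales}
A step depends on one number $L$, which is always assumed to exceed a sufficiently large absolute constant. Put
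\begin{equation}\label{eq:scales}
 D=e^L,\qquad \ell=e^{-L^{3/2}},\qquad \delta=e^{-L^2/3}.
\end{equation}
The number $D$ bounds the flow that we perturb, $\ell$ is the radius of the new wave, and $\delta^{-2}$ is its frequency. The next step uses $L_+=L^2$, so that $D_+=e^{L^2}=\delta^{-3}$. We use without comment that, for each fixed $C$,
\[
 L^C\le D^{1/2},\qquad D^C\ell\le D^{-1},\qquad \ell^{-C}\delta^{1/2}\le\ell .
\]

\subsection{Provenance}
Only the proof is new. The following ideas come from~\cite{OpenAI,ABC}: the succession of waves at a fixed point, the stretched frame and the reduced equation \eqref{eq:reduced}, the time weight, the profile with almost nonnegative slope, and the endpoint problem under an upper bound on the pressure Hessian. That bound goes back to Brenier~\cite{Brenier}. From~\cite{ABC} we also take the initial shear and the device of switching on a wave by a cutoff whose error is left to the next step. The substitution \eqref{eq:LG} is the classical Liouville--Green transformation, and is a linear counterpart of the Riccati ansatz in \cite[Section~2]{ABC}.

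Gevrey estimates are used in~\cite{OpenAI}. The construction in~\cite{SWZ} also works with trajectories in a Gevrey class, and formulas of the type \eqref{eq:laminate} appear in its Section~2.2; there each step is made exact by a Newton iteration. Splitting a displacement into a mean and an oscillation is familiar from~\cite{AM}, and stopping an iteration that loses derivatives after many steps is familiar from averaging theory~\cite{Neishtadt}. Lei and Ren~\cite{LeiRen} replace a hierarchy of corrections by a fixed-point problem for the forced Navier--Stokes equations.

\subsection{AI statement}
This paper was written by Claude, an AI model. The proof has not been formally verified.

\section{Waves and their amplification}\label{sec:waves}

\subsection{Admissible waves}
Let $M(t)$ be a continuous $3\times3$ matrix. A \emph{wave over $M$} is a pair of nowhere vanishing vectors $\kappa(t),b(t)$ with
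\begin{equation}\label{eq:wave}
 \kappa'=-M^T\kappa,\qquad b'=-Mb+\varpi\kappa,\qquad
 \varpi=\frac{2\kappa\cdot Mb}{|\kappa|^2},\qquad \kappa\cdot b=0 .
\end{equation}
This value of $\varpi$ keeps $\kappa\cdot b$ constant. For fixed $\kappa$ the equation for $b$ is linear, and we call its solutions orthogonal to $\kappa$ \emph{amplitudes}. The \emph{strength}, \emph{frame} and \emph{couplings} of a wave are
\[
 \sigma=|\kappa||b|,\qquad E_1=\frac\kappa{|\kappa|},\quad E_2=\frac b{|b|},\quad E_3=E_1\times E_2,\qquad
 \nu=E_1\cdot ME_2,\quad \eta=E_3\cdot ME_2 .
\]
Since $b'=-(I-2E_1\otimes E_1)Mb$, we have $|b'|\le|M||b|$ and
\begin{equation}\label{eq:frame}
 E_2'=\nu E_1-\eta E_3,\qquad |E_i'|\le2|M|,\qquad |\sigma'|\le2|M|\sigma .
\end{equation}

\begin{definition}\label{def:admissible}
A wave over $M$ on $[\ta,1]$, with \emph{activation time} $0\le\ta\le1-1/D$, is \emph{admissible at scale $L$} if there are a continuous nondecreasing weight $\gamma:[0,1]\to(0,1]$ and a smooth cutoff $\chi:[0,1]\to[0,1]$ with the following properties.
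\begin{enumerate}[label=(W\arabic*),leftmargin=*]
\item $\varpi>0$ on $[\ta,1]$.
\item $\sigma\le D^7\gamma$ on $[\ta,1]$, and every amplitude $\tilde b$ satisfies
\[
 \frac{|\tilde b(t)|}{\gamma(t)}\le D\,\frac{|\tilde b(t')|}{\gamma(t')}\qquad(\ta\le t'\le t\le1).
\]
\item $\chi=0$ on $[0,\ta)$ and $\chi=1$ on $[1-1/D,1]$. Moreover $|\chi'|\le D$ and $|\chi'|\gamma\le e^{-2L^4}$.
\item At $t=1$ we have $\sigma=D^6$, $L^{-1}\le\nu\le L$ and $\frac12\le L^{20}\eta/\nu\le2$.
\end{enumerate}
\end{definition}

We set $\chi b=0$, $\chi\varpi=0$ and $\chi\,b\otimes\kappa=0$ on $[0,\ta)$, and likewise with $\chi'$ in place of $\chi$. The first three conditions allow us to insert the wave into a flow. The fourth makes its shear produce another admissible wave.

\subsection{Amplification by the preceding shear}

\begin{proposition}\label{prop:succession}
Let $M\in C^1([0,1])$ satisfy $|M|+|M'|\le D$, and let $(\kappa,b)$ be a wave over $M$ that is admissible at scale $L$. Let $M_+\in C([0,1])$ satisfy
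\[
 |M_+-M-b\otimes\kappa|\le1/D\qquad\text{on }[1-1/D,1].
\]
Then there is a wave $(\kappa_+,b_+)$ over $M_+$, admissible at scale $L^2$, whose activation time $t_+$ satisfies
\begin{equation}\label{eq:vort}
 D^{-3}\le1-t_+\le D^{-2},\qquad
 \kappa_+\cdot\omega(M_+)\ge D^5|\kappa_+|\quad\text{on }[t_+,1].
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu,\eta$ denote the couplings at $t=1$, and put
\[
 \varepsilon=\frac\eta\nu,\qquad r=(2\nu D^6)^{1/2},\qquad S=\frac{D^6}r,\qquad
 T=\Bigl(\frac{2L^{40}}\varepsilon\Bigr)^{1/2},\qquad t_+=1-\frac Tr .
\]
By (W4), $L^{30}\le T\le2L^{30}$ and $L^{29}D^{-3}\le1-t_+\le L^{31}D^{-3}$. We work on $[t_+,1]$ in the time $\tau=r(t-t_+)\in[0,T]$. In this proof primes denote derivatives in $\tau$, and $\cO$ denotes any quantity bounded by $L^C/D$ on this interval. Such a quantity is smaller than any fixed power of $\varepsilon$ and of $1/T$.

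\emph{Step 1. The stretched frame.}
By \eqref{eq:frame}, the couplings of $(\kappa,b)$ have $t$-derivatives at most $5D^2$. On $[t_+,1]$ they therefore equal $\nu+\cO$ and $\eta+\cO$, and the strength is $D^6(1+\cO)$. Let $P$ be the matrix with columns $E_1,SE_2,E_3$. If $A$ has the entries $A_{ij}$ in the frame, then $r^{-1}P^{-1}AP$ is obtained by multiplying $A_{12}$ and $A_{32}$ by $S/r=1/(2\nu)$, $A_{21}$ by $1/(rS)=D^{-6}$, and every other entry by at most $1/r$. We apply this to $M_+$ and to the matrix with entries $E_i\cdot\partial_tE_j$, and obtain
\begin{align*}
 \sM&:=r^{-1}P^{-1}M_+P=e_2\otimes e_1+\tfrac12(e_1+\varepsilon e_3)\otimes e_2+\cO,\\
 \Theta&:=P^{-1}P'=\tfrac12(e_1-\varepsilon e_3)\otimes e_2+\cO,\\
 \Gamma&:=(P^TP)^{-1}=\operatorname{diag}(1,0,1)+\cO .
\end{align*}
For $\kappa_+=P^{-T}\sk$ and $b_+=P\sbb$, the equations \eqref{eq:wave} over $M_+$ become
\begin{equation}\label{eq:scaled}
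 \sk'=(\Theta-\sM)^T\sk,\qquad
 \sbb'=-(\sM+\Theta)\sbb+\frac{2\sk\cdot\sM\sbb}{\sk\cdot\Gamma\sk}\,\Gamma\sk,\qquad \sk\cdot\sbb=0 .
\end{equation}
Choose $\sk(0)=e_3$. Up to coefficients $\cO$, the first equation is $\sk_1'=-\sk_2$, $\sk_2'=-\varepsilon\sk_3$, $\sk_3'=0$. This system is nilpotent, so its propagator is at most $CT^2$, and Duhamel's formula gives
\begin{equation}\label{eq:k}
 \sk=(\theta,-\theta',1)+\cO,\qquad |\kappa_+|=n+\cO,\qquad
 \text{where }\theta=\tfrac12\varepsilon\tau^2,\quad n=(1+\theta^2)^{1/2}.
\end{equation}
Note that $\theta(T)=L^{40}$, $\theta'^2=2\varepsilon\theta$ and $2\theta\le n^2$.

\emph{Step 2. The amplitude equation.}
Write $\sbb=(-v,y,\sbb_3)$. Up to terms linear in $(y,v)$ with coefficients $\cO$, orthogonality and \eqref{eq:scaled} give
\begin{equation}\label{eq:components}
 \sbb_3=\theta v+\theta'y,\qquad \sM\sbb=(\tfrac12y,-v,\tfrac12\varepsilon y),\qquad
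 2\sk\cdot\sM\sbb=(\theta+\varepsilon)y+2\theta'v,
\end{equation}
and hence
\begin{equation}\label{eq:reduced}
 y'=v,\qquad (n^2v)'=(1-\varepsilon\theta)y .
\end{equation}
Introduce the unknowns
\begin{equation}\label{eq:LG}
 w_1=n^{1/2}y,\qquad w_2=n^{1/2}\bigl(nv+\tfrac12n'y\bigr).
\end{equation}
This change of variables and its inverse are bounded by $L^C$. Since $nn''+n'^2=3\varepsilon\theta$ and $n'^2=2\varepsilon\theta^3/n^2$, it turns \eqref{eq:reduced} into
\[
 nw_1'=w_2,\qquad
 nw_2'=\bigl(1-\varepsilon\theta+\tfrac12nn''+\tfrac14n'^2\bigr)w_1
 =\Bigl(1+\frac{\varepsilon\theta}{2n^2}\Bigr)w_1 .
\]
Restoring the errors, we find that every amplitude solves the exact system
\begin{equation}\label{eq:cooperative}
 nw'=\begin{pmatrix}0&1\\1&0\end{pmatrix}w+\mathsf E(\tau)w,\qquad |\mathsf E_{ij}|\le\varepsilon,
\end{equation}
with one and the same matrix $\mathsf E$.

\emph{Step 3. Growth.}
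Let $b_+$ be the amplitude with $w(0)=(1,1)$. While $w_1>0$, the ratio $\mu=w_2/w_1$ satisfies
\[
 |n\mu'-(1-\mu^2)|\le\varepsilon(1+|\mu|)^2 .
\]
So $\mu'<0$ at $\mu=1+3\varepsilon$ and $\mu'>0$ at $\mu=1-3\varepsilon$. It follows that on all of $[0,T]$
\begin{equation}\label{eq:mu}
 w_1>0,\qquad |\mu-1|\le3\varepsilon,\qquad nw_1'\ge\tfrac12w_1 .
\end{equation}
Put $\gamma=w_1(\tau)/w_1(T)$, extended as a constant to $t\le t_+$. Since $|\sbb|\le L^Cy$, we have $|b_+|=Sy(1+\cO)$, so the strength of the new wave is $Sn^{1/2}w_1(1+\cO)$. As $n$ increases, the strength is at most $2\gamma$ times its final value. At the end of the proof we multiply $b_+$ by the positive constant that makes this final value $D_+^6$. This gives the first part of (W2).

The off-diagonal coefficients of \eqref{eq:cooperative} are positive, so its propagator from $\tau_1$ to $\tau_2\ge\tau_1$ has nonnegative entries. It maps $w(\tau_1)$ to $w(\tau_2)$. By \eqref{eq:mu}, each entry is therefore at most $2w_1(\tau_2)/w_1(\tau_1)$. Returning to the amplitudes costs a factor $SL^C\le D_+$, which proves the rest of (W2).

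For $\tau\le\varepsilon^{-1/2}$ we have $n\le2$, so $w_1'\ge w_1/4$. Thus, for $\tau\le1$,
\[
 \gamma\le\exp\bigl(-\tfrac14(\varepsilon^{-1/2}-1)\bigr)\le e^{-L^9}.
\]
Let $\chi$ be a fixed smooth function of $\tau$ that increases from $0$ for $\tau\le0$ to $1$ for $\tau\ge1$. Then $|\partial_t\chi|\le Cr\le D_+$ and $|\partial_t\chi|\gamma\le Cre^{-L^9}\le e^{-2L^8}$. Also $(T-1)/r\ge1/D_+$. This is (W3) at scale $L^2$.

\emph{Step 4. The new couplings.}
By \eqref{eq:LG}, the ratio $Y=v/y$ equals $\mu/n-\theta\theta'/(2n^2)$. We have $\kappa_+=P\Gamma\sk$, $M_+b_+=rP\sM\sbb$ and $\det P=S$. Hence \eqref{eq:k} and \eqref{eq:components} give
\begin{align}
 \frac{2\kappa_+\cdot M_+b_+}{ry}
 &=\theta+\varepsilon+2\theta'Y+\cO
 =\Bigl(1-\frac{2\varepsilon\theta}{n^2}\Bigr)\theta+\varepsilon+\frac{2\theta'\mu}n+\cO,\label{eq:nu}\\
 \frac{2\det(\kappa_+,b_+,M_+b_+)}{rSy^2}
 &=2n^2Y^2+2\theta\theta'Y+\varepsilon\theta-1+\cO
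 =2\mu^2-1+\frac{\varepsilon\theta}{n^2}+\cO .\label{eq:eta}
\end{align}
The right side of \eqref{eq:nu} is at least $\varepsilon/2$, which proves (W1). At $\tau=T$ it equals $L^{40}+O(1)$, while the right side of \eqref{eq:eta} is $1+O(\varepsilon)$. The couplings of the new wave are
\[
 \nu_+=\frac{\kappa_+\cdot M_+b_+}{|\kappa_+||b_+|},\qquad
 \eta_+=\frac{\det(\kappa_+,b_+,M_+b_+)}{|\kappa_+||b_+|^2}.
\]
Since $r/(2S)=\nu$, at $t=1$ we obtain $\nu_+=\nu(1+O(\varepsilon))$ and $\eta_+=L^{-40}\nu(1+O(\varepsilon))$. With the normalization of $b_+$ from Step~3, this is (W4) at scale $L^2$.

Finally, $\omega(M_+)=D^6(E_3+\cO)$, $\kappa_+\cdot E_3=\sk_3=1+\cO$ and $|\kappa_+|\le2L^{40}$. This proves \eqref{eq:vort}.
\end{proof}

\section{Localized waves over an approximate flow}\label{sec:local}

\subsection{Gevrey norms}
We consider functions of $(t,a)\in[0,1]\times\T$ that may also depend on a phase $s\in\R/\mathbb Z$. They are smooth in $(a,s)$, with all derivatives continuous in $t$. Let $|f|_n=\max_{|\alpha|=n}\sup|\partial^\alpha f|$, where the derivatives are in $(a,s)$ and the supremum is over all variables. Put
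\[
 \|f\|_\rho=\sum_{n\ge0}\frac{\rho^n}{n!^2}|f|_n,\qquad
 \|f\|_{\rho,2}=\|f\|_\rho+\|f_t\|_\rho+\|f_{tt}\|_\rho .
\]
The second norm is used for functions that are $C^2$ in time.

\begin{lemma}\label{lem:gevrey}
Let $0<\rho'<\rho\le1$, and let $\partial$ be a first derivative in $a$ or $s$. Then
\begin{gather}
 \|fg\|_\rho\le\|f\|_\rho\|g\|_\rho,\qquad
 \|\partial f\|_{\rho'}\le\frac{4\|f\|_\rho}{(\rho-\rho')^2},\label{eq:algebra}\\
 \sum_{n\ge1}\frac{\rho'^n}{n!^2}|f|_n\le\frac{\rho'}\rho\|f\|_\rho .\label{eq:tail}
\end{gather}
\end{lemma}
\begin{proof}
Leibniz' rule gives $|fg|_n\le\sum_i\binom ni|f|_i|g|_{n-i}$, and $\binom ni n!^{-2}\le i!^{-2}(n-i)!^{-2}$. For the derivative put $x=(\rho'/\rho)^{1/2}$ and use $(n+1)x^n\le(1-x)^{-1}\le2\rho/(\rho-\rho')$. The last bound holds term by term.
\end{proof}

The same proof applies if the supremum in $a$ is replaced by the $L^2$ norm, for one factor in the case of a product. For $\|\cdot\|_{\rho,2}$ the product bound holds with an extra factor $2$.

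\subsection{Parents}
\begin{definition}\label{def:parent}
A \emph{parent of scale $L$} is a map $X:[0,1]\times\R^3\to\R^3$, of class $C^2$ in time with values in $C^\infty$, such that $X-a$ is periodic and odd in $a$, and such that $F=\nabla X$ and $J=\det F$ satisfy the following.
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item $\|F\|_{1/D,2}\le D^{1/7}$.
\item $F^TX_{tt}\equiv R$ for an odd field $R$ with $\|R\|_{1/D}+\|J-1\|_{1/D,2}\le\delta^3$.
\item $F_{tt}F^{-1}\ge-(1-1/L)I$.
\end{enumerate}
\end{definition}

We do not require $X(0,a)=a$. Put $F_0(t)=F(t,0)$ and call $M=F_0'F_0^{-1}$ the \emph{central gradient} of $X$. Since $|F^{-1}|\le2|F|^2\le2D^{2/7}$ and $M'=F_0''F_0^{-1}-M^2$, we have
\begin{equation}\label{eq:M}
 |M|+|M'|\le D .
\end{equation}

Until the end of Section~\ref{sec:step} we fix a parent of scale $L$ and a wave $(\kappa,b)$ over its central gradient that is admissible at scale $L$. By \eqref{eq:wave}, the vector $k=F_0^T\kappa$ is constant. Replacing $(\kappa,b)$ by $(c\kappa,b/c)$ with $c>0$ affects neither admissibility nor $b\otimes\kappa$, so we may assume $|k|=1$. Then
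\begin{equation}\label{eq:wave-size}
 D^{-1}\le|\kappa|\le D,\qquad |b|+\varpi\le D^C\gamma\qquad\text{on }[\ta,1].
\end{equation}
Both linear problems involve the operator
\begin{equation}\label{eq:L}
 \cL z=F^T(Fz_{tt}+2F_tz_t)=F^T\bigl((Fz)_{tt}-F_{tt}z\bigr).
\end{equation}
Its coefficients $\mathsf c=(F^TF,2F^TF_t)$ satisfy $\|\mathsf c\|_{1/D}\le D$. By \eqref{eq:tail},
\begin{equation}\label{eq:coeff}
 |\mathsf c|_1\le D^2,\qquad \sum_{n\ge1}\frac{\rho^n}{n!^2}|\mathsf c|_n\le D^2\ell^2\qquad(\rho\le\ell^2).
\end{equation}

\subsection{Profiles and the transverse equation}
Write $\av f$ for the average of $f$ over $s$, and $\partial_s^{-1}f$ for the primitive of $f-\av f$ with zero average. Both operations are convolutions in $s$ that do not increase our norms. A \emph{profile} is a function $z(t,a,s)$ with $\av z=0$ that vanishes for $t<\ta$ and for $|a|\ge\ell$. We measure profiles relative to the weight:
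\[
 \|z\|^\gamma_\rho=\|z/\gamma\|_\rho,\qquad
 \|z\|^\gamma_{\rho,2}=\|z\|^\gamma_\rho+\|z_t\|^\gamma_\rho+\|z_{tt}\|^\gamma_\rho .
\]
These norms dominate the unweighted ones. Parity always refers to $(a,s)\mapsto(-a,-s)$.

If $f$ is independent of $s$ for $|a|\ge\ell$, we put
\[
 f^\natural(t,a)=f(t,a,\delta^{-2}k\cdot a)\qquad(a\in[-\tfrac12,\tfrac12]^3).
\]
This defines a smooth function on $\T$, and $\nabla(f^\natural)=(\nabla f+\delta^{-2}f_s\otimes k)^\natural$. Hence $|f^\natural|_n\le(1+\delta^{-2})^n|f|_n$, and
\begin{equation}\label{eq:graph}
 \|f^\natural\|_{1/D_+}\le\|f\|_{\ell^2/4},\qquad
 (kh_s)^\natural\equiv-\delta^2(\nabla h)^\natural\quad\text{for every scalar profile }h .
\end{equation}

Let $\cL_0$ be the operator \eqref{eq:L} with $F$ replaced by $F_0$. A profile sees the coefficients only on $|a|\le\ell$, so \eqref{eq:coeff} gives
\begin{equation}\label{eq:freeze}
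 \|(\cL-\cL_0)z\|^\gamma_\rho\le D^C\ell\,\|z\|^\gamma_{\rho,2}\qquad(\rho\le\ell^2).
\end{equation}

\begin{lemma}\label{lem:transverse}
There is a linear map $(f,h)\mapsto(z,q)$ between pairs of profiles, which commutes with $\partial_s$ and preserves oddness, such that
\[
 \cL z-kq=f,\qquad k\cdot z=h,\qquad
 \|z\|^\gamma_{\rho,2}+\|q\|^\gamma_\rho\le D^C\bigl(\|f\|^\gamma_\rho+\|h\|^\gamma_{\rho,2}\bigr)\quad(\rho\le\ell^2).
\]
\end{lemma}
\begin{proof}
Subtracting $kh$ from $z$, we may assume $h=0$. We then impose $z=z_t=0$ at $t=0$. Consider first the problem with $\cL_0$ in place of $\cL$. Its solution vanishes for $t\le\ta$. For $\tilde b=F_0z_t$ it reads
\[
 \tilde b'+M\tilde b=q\kappa+F_0^{-T}f,\qquad \kappa\cdot\tilde b=0 .
\]
Differentiating the constraint gives $|\kappa|^2q=2\kappa\cdot M\tilde b-\kappa\cdot F_0^{-T}f$. So $\tilde b$ solves the amplitude equation in \eqref{eq:wave}, forced by the projection of $F_0^{-T}f$ onto $\kappa^\perp$. At each $(a,s)$, Duhamel's formula and (W2) give $|\tilde b|\le D^C\gamma\sup_t|f/\gamma|$. The same bound follows for $z_t$, for $q$ and $z_{tt}$ by the equations, and for $z$ because $\gamma$ is nondecreasing.

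The solution map for $\cL_0$ commutes with all derivatives in $(a,s)$, so it satisfies the stated estimate. By \eqref{eq:freeze}, a Neumann series gives the solution map for $\cL$ with twice the bound. Every term of the series maps profiles to profiles, commutes with $\partial_s$ and preserves parity, since $F$ is even.
\end{proof}

\subsection{The leading wave}
Let $\psi(s)=\exp(1-(1-4s^2)^{-1})$ for $|s|<1/2$, and $\psi=0$ elsewhere. Then $0\le\psi\le\psi(0)=1$, and Cauchy's estimates give $|\psi^{(n)}|\le C^{n+1}n!^2$. Define an even envelope $g$ and an odd $1$-periodic function $\phi$ by
\[
 g(a)=\prod_{i=1}^3\psi(a_i/\ell),\qquad
 \phi'(s)=\psi(s/\ell)-\ell\int_\R\psi\quad(|s|\le\tfrac12),\qquad \phi(0)=0 .
\]
The norms $\|\cdot\|_{\ell^2}$ of $g$, $\phi$ and $\phi'$ are at most $C$. The function $\beta=(g\phi')^\natural$ vanishes for $|a|\ge\ell$ and satisfies
\begin{equation}\label{eq:beta}
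 -\ell\le\beta\le1,\qquad \beta(0)\ge1-\ell .
\end{equation}
Put $\zeta(t)=\int_0^t\chi F_0^{-1}b\dd t'$. By \eqref{eq:wave}, \eqref{eq:wave-size} and (W3),
\begin{equation}\label{eq:zeta}
 \begin{gathered}
 k\cdot\zeta=0,\qquad F_0\zeta'=\chi b,\qquad F_0\zeta''+2F_0'\zeta'=\chi\varpi\kappa+\chi'b,\\
 |\zeta|+|\zeta'|+|\zeta''|\le D^C\gamma,\qquad |\chi'b|\le D^Ce^{-2L^4}.
 \end{gathered}
\end{equation}

\begin{lemma}\label{lem:leading}
There are odd profiles $z^0,q^0,f^0$ with $\cL z^0-kq^0=f^0$, $k\cdot z^0=0$ and
\[
 \|z^0\|^\gamma_{\ell^2,2}+\|q^0\|^\gamma_{\ell^2}\le D^C,\qquad
 \|z^0_s-g\phi'\zeta\|_{\ell^2,2}\le D^C\ell,\qquad
 \|f^0\|_{\ell^2}\le D^Ce^{-2L^4}.
\]
\end{lemma}
\begin{proof}
Put $f^0=g\phi\chi'F_0^Tb$. By \eqref{eq:zeta}, the pair $(g\phi\zeta,\,g\phi\chi\varpi)$ solves the equations with $\cL_0$ in place of $\cL$. Subtract from it the solution of Lemma~\ref{lem:transverse} with data $((\cL-\cL_0)(g\phi\zeta),0)$. By \eqref{eq:freeze}, applied to $g\phi\zeta$ and to $g\phi'\zeta$, this correction and its derivative in $s$ have norm at most $D^C\ell$.
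\end{proof}

\section{The endpoint problem for the mean}\label{sec:mean}

In this section all functions are independent of $s$. We prescribe the divergence-free part of the displacement at both ends of $[0,1]$ and leave its initial velocity free. This is the only place where (P3) is used.

\begin{lemma}\label{lem:mean}
There is a linear map $(f,h)\mapsto\bar z$ such that
\[
 \cL\bar z\equiv f,\qquad \diver\bar z=h-\int_{\T}h\dd a,\qquad
 \|\bar z\|_{\rho-\ell^3,2}\le\ell^{-C}\bigl(\|f\|_\rho+\|h\|_{\rho,2}\bigr)
\]
for $\ell^2/2\le\rho\le\ell^2$. If $f$ is odd and $h$ is even, then $\bar z$ is odd.
\end{lemma}
\begin{proof}
Write $\bar z=\nabla\Delta^{-1}(h-\int h)+y$ and $\tilde f=f-\cL\nabla\Delta^{-1}(h-\int h)$. With $H=\PP L^2$, we seek $y$ with values in $H$ such that
\begin{equation}\label{eq:bvp}
 \PP\cL y=\PP\tilde f,\qquad y(0)=y(1)=0 .
\end{equation}

\emph{Existence.}
By \eqref{eq:L}, the weak form of \eqref{eq:bvp} on $H^1_0(0,1;H)$ is
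\[
 \mathcal Q(y,w):=\iint\bigl((Fy)_t\cdot(Fw)_t+F_{tt}y\cdot Fw\bigr)\dd a\dd t=-\iint\tilde f\cdot w\dd a\dd t .
\]
For $\xi=Fy$, condition (P3) and Poincar\'e's inequality in time give
\[
 \mathcal Q(y,y)\ge\iint\bigl(|\xi_t|^2-|\xi|^2\bigr)\ge\frac12\iint|\xi_t|^2\ge D^{-C}\iint|y_t|^2 ,
\]
where the last step uses $y_t=F^{-1}(\xi_t-F_tF^{-1}\xi)$. The Lax--Milgram theorem yields a unique weak solution, with $\|y\|_{H^1_tL^2}\le D^C\|\tilde f\|_{C_tL^2}$. Uniqueness gives the assertion on parity.

\emph{Regularity in time.}
Put $K=F^TF$. In the sense of distributions,
\[
 \partial_t(\PP Ky_t)=\PP\bigl(\tilde f+(K_t-2F^TF_t)y_t\bigr).
\]
The operator $\PP K(t)$ on $H$ is symmetric, bounded below by $D^{-C}$, and $C^1$ in $t$ with derivative at most $D^C$. So $y_t$ belongs to $H^1(0,1;H)$ and is continuous. Then $y_{tt}=(\PP K)^{-1}\PP(\tilde f-2F^TF_ty_t)$ is continuous as well, and
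\begin{equation}\label{eq:L2}
 \|y\|_{C^2_tL^2}\le D^C\|\tilde f\|_{C_tL^2}.
\end{equation}

\emph{Regularity in the label.}
Translations in $a$ preserve $H$ and the boundary conditions. Applying \eqref{eq:L2} to difference quotients shows, by induction on the order, that every $\partial^\alpha y$ lies in $C^2_tL^2$ and solves the differentiated problem. Let $y_n$ and $f_n$ be the maxima over $|\alpha|=n$ of $\|\partial^\alpha y\|_{C^2_tL^2}$ and $\|\partial^\alpha\tilde f\|_{C_tL^2}$. Then \eqref{eq:L2} gives
\[
 y_n\le D^C\Bigl(f_n+\sum_{i=1}^n\binom ni|\mathsf c|_i\,y_{n-i}\Bigr).
\]
Multiply by $\rho^n/n!^2$ and sum over $n\le n_0$. By \eqref{eq:coeff}, the terms containing $\mathsf c$ contribute at most $D^C\ell^2\le1/2$ times the left side. We absorb them and let $n_0\to\infty$. Since $\nabla\Delta^{-1}$ is bounded on $L^2$ and commutes with derivatives, we find
\[
 \sum_{n\ge0}\frac{\rho^n}{n!^2}\max_{|\alpha|=n}\|\partial^\alpha\bar z\|_{C^2_tL^2}\le D^C\bigl(\|f\|_\rho+\|h\|_{\rho,2}\bigr).
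\]
The embedding $H^2(\T)\subset L^\infty$ costs two derivatives. Two applications of \eqref{eq:algebra}, each reducing the radius by $\ell^3/2$, complete the proof.
\end{proof}

\section{From the leading wave to the next parent}\label{sec:step}

\begin{proposition}\label{prop:step}
There is a parent $X_+=X+\bar\Xi+\Xi^\circ$ of scale $L^2$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\|\bar\Xi\|_{\ell^2/2,2}\le\delta$.
\item $\Xi^\circ$ vanishes for $t<\ta$ and for $|a|\ge\ell$, and $\|\Xi^\circ\|_{C^2_tL^\infty}\le\delta$.
\item The central gradient of $X_+$ satisfies $|M_+-M-\chi\,b\otimes\kappa|\le1/D$ on $[0,1]$.
\end{enumerate}
\end{proposition}

\subsection{The equations for the perturbation}
The unknown is an odd triple $W=(\bar z,z,q)$, where $\bar z$ is independent of $s$ and $z,q$ are profiles. Put
\begin{equation}\label{eq:ansatz}
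 \bar\xi=F\bar z,\qquad \xi=Fz,\qquad \bar\Xi=\delta\bar\xi,\qquad \Xi^\circ=\delta^2\xi^\natural .
\end{equation}
The deformation of $X_+=X+\bar\Xi+\Xi^\circ$ is then
\begin{equation}\label{eq:Fplus}
 F_+=\bigl(F+\xi_s\otimes k+\delta\nabla\bar\xi+\delta^2\nabla\xi\bigr)^\natural .
\end{equation}
Define
\[
 \mathcal AW=(\cL\bar z,\ \diver\bar z,\ \cL z-kq,\ k\cdot z).
\]
We consider quadruples $\cE$ of this type: $\cE_1$ and $\cE_2$ are independent of $s$, $\cE_3$ and $\cE_4$ are profiles, $\cE_2$ is even and the other three are odd. The norms are
\begin{align*}
 \|W\|_\rho&=\|\bar z\|_{\rho,2}+\|z\|^\gamma_{\rho,2}+\|q\|^\gamma_\rho,\\
 \|\cE\|_\rho&=\|\cE_1\|_\rho+\|\cE_2\|_{\rho,2}+\|\cE_3\|^\gamma_\rho+\|\cE_4\|^\gamma_{\rho,2}.
\end{align*}
We write $\cE\simeq\cE'$ if $\cE_1\equiv\cE_1'$, if $\cE_2-\cE_2'$ depends only on time, and if the last two components agree. Lemmas~\ref{lem:transverse} and~\ref{lem:mean} give a linear map $\mathcal G$ with
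\begin{equation}\label{eq:G}
 \mathcal A\mathcal G\cE\simeq\cE,\qquad
 \|\mathcal G\cE\|_{\rho-\ell^3}\le\ell^{-C}\|\cE\|_\rho\qquad(\ell^2/2\le\rho\le\ell^2).
\end{equation}

\begin{lemma}\label{lem:errors}
There is a map $\cN$ from triples to quadruples such that $\cE=\mathcal AW+\delta\cN(W)$ satisfies
\begin{equation}\label{eq:errors}
 F_+^T(X_+)_{tt}\equiv\delta\cE_1+\delta^2\cE_3^\natural,\qquad
 \det F_+-1=\delta\cE_2+(\partial_s\cE_4)^\natural .
\end{equation}
If $\ell^2/2\le\rho\le\ell^2$ and $\|W\|_\rho,\|W'\|_\rho\le\ell^{-1}$, then
\begin{equation}\label{eq:lipschitz}
 \|\cN(W)\|_{\rho-\ell^3}\le\ell^{-C},\qquad
 \|\cN(W)-\cN(W')\|_{\rho-\ell^3}\le\ell^{-C}\|W-W'\|_\rho .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Momentum.}
Write $X_+-X=\Xi=FZ$. Taking the antisymmetric part of the gradient in (P2) gives
\[
 \Omega:=F^TF_{tt}-F_{tt}^TF=\nabla R-(\nabla R)^T .
\]
Since $(\nabla\Xi)^TX_{tt}=\nabla(\Xi\cdot X_{tt})-F_{tt}^T\Xi$, we obtain
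\[
 F_+^T(X_+)_{tt}\equiv R+\cL Z+\Omega Z+(\nabla\Xi)^T\Xi_{tt}.
\]
Here $Z=\delta\bar z+\delta^2z^\natural$, and the last term is the evaluation of
\[
 \delta k\,\partial_s(\xi\cdot\bar\xi_{tt})+\delta^2k\,(\xi_s\cdot\xi_{tt})
 +\delta^2(\nabla\bar\xi+\delta\nabla\xi)^T(\bar\xi+\delta\xi)_{tt}.
\]
We add and subtract $\delta^2kq$. Then we apply the second relation in \eqref{eq:graph} to the first term above, to the part of the second with zero average, and to $\delta^2kq$. Each of them gains a factor $\delta^2$. This gives the first identity in \eqref{eq:errors}, with
\begin{align*}
 \cN_1&=\delta^{-2}R+\delta^{-1}\Omega\bar z+(\nabla\bar\xi)^T\bar\xi_{tt}
   +k\av{\xi_s\cdot\xi_{tt}}+\delta^2\av{(\nabla\xi)^T\xi_{tt}},\\
 \cN_3&=\delta^{-1}\Omega z+(\nabla\bar\xi)^T\xi_{tt}-(\nabla\bar\xi_{tt})^T\xi
   +\delta\bigl((\nabla\xi)^T\xi_{tt}-\av{(\nabla\xi)^T\xi_{tt}}\bigr)
   -\delta\nabla\partial_s^{-1}(\xi_s\cdot\xi_{tt}+q).
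\end{align*}

\emph{Volume.}
Put $\bar F=F+\delta\nabla\bar\xi$, which is independent of $s$. The determinant is affine along matrices of rank one, so
\[
 \det(\bar F+\xi_s\otimes k+\delta^2\nabla\xi)=\det\bar F+k\cdot(\adj\bar F)\xi_s+\delta^2\mathcal P_1 .
\]
Here $\mathcal P_1$ is a polynomial in $\delta,\bar F,\xi_s\otimes k,\nabla\xi$, and each of its monomials contains an entry of $\nabla\xi$. Piola's identity gives $\operatorname{tr}((\adj F)\nabla\bar\xi)=\diver((\adj F)\bar\xi)=\diver(J\bar z)$. Thus
\[
 \det\bar F=J+\delta\diver(J\bar z)+\delta^2\mathcal P_2,\qquad \adj\bar F=\adj F+\delta\mathcal P_3,
\]
with polynomials $\mathcal P_2,\mathcal P_3$ in $\delta,F,\nabla\bar\xi$. The second identity in \eqref{eq:errors} follows, with
\begin{align*}
 \cN_2&=\delta^{-2}(J-1)+\delta^{-1}\diver((J-1)\bar z)+\mathcal P_2+\av{\mathcal P_1},\\
 \cN_4&=\delta^{-1}(J-1)\,k\cdot z+k\cdot\mathcal P_3\xi+\delta\,\partial_s^{-1}\mathcal P_1 .
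\end{align*}

\emph{Estimates.}
The four components have the required parities, and $\cN_3,\cN_4$ are profiles. Negative powers of $\delta$ occur only together with $R$, $\Omega$ or $J-1$, and (P2) compensates for them. Every term has degree at most three in $W$, and at most two derivatives in $(a,s)$ act on any factor. The terms of $\cN_1,\cN_3$ have at most two time derivatives on any factor, and none on $q$. The terms of $\cN_2,\cN_4$ have no time derivatives and do not contain $q$. Finally, each term of $\cN_3,\cN_4$ contains a factor $z$ or $q$, which carries the weight $\gamma$; its other factors are estimated without weight. Hence (P1) and \eqref{eq:algebra} give \eqref{eq:lipschitz}.
\end{proof}

\subsection{The iteration}
Let $W_0=(0,z^0,q^0)$ be the wave of Lemma~\ref{lem:leading}, so that $\mathcal AW_0=(0,0,f^0,0)$. Put $N=\lceil D\rceil$ and
\[
 W_{n+1}=W_0-\delta\,\mathcal G\cN(W_n)\quad(0\le n<N),\qquad \rho_n=\ell^2-2n\ell^3 .
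\]
Since $N\ell\le1/6$, all these radii are at least $2\ell^2/3$. We claim that
\begin{equation}\label{eq:picard}
 \|W_n\|_{\rho_n}\le\ell^{-1},\qquad \|W_n-W_{n-1}\|_{\rho_n}\le\delta^{n/2}\qquad(1\le n\le N).
\end{equation}
We have $\|W_0\|_{\rho_0}\le D^C\le\frac12\ell^{-1}$. By \eqref{eq:G} and \eqref{eq:lipschitz}, the first difference is at most $\delta\ell^{-C}\le\delta^{1/2}$. As long as the first bound in \eqref{eq:picard} holds, each later difference is at most $\delta\ell^{-C}$ times the preceding one. The differences sum to at most $2\delta^{1/2}$, so the first bound persists. This proves the claim.

We take $W=W_N$. Then
\begin{equation}\label{eq:final}
 \|W-W_0\|_{\ell^2/2}\le2\delta^{1/2},\qquad
 \mathcal AW+\delta\cN(W)\simeq(0,0,f^0,0)+\cE^*,
\end{equation}
where $\cE^*=\delta(\cN(W_N)-\cN(W_{N-1}))$ satisfies $\|\cE^*\|_{\ell^2/2}\le\delta^{N/2}\le e^{-D}$.

\subsection{The new parent}
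\begin{proof}[Proof of Proposition~\ref{prop:step}]
Define $X_+$ by \eqref{eq:ansatz} with this $W$. Properties (i) and (ii) follow from \eqref{eq:final} and Lemma~\ref{lem:leading}. By \eqref{eq:Fplus}, \eqref{eq:algebra} and \eqref{eq:graph}, we have $\|F_+\|_{1/D_+,2}\le\ell^{-C}\le D_+^{1/7}$. This is (P1) at scale $L^2$.

By \eqref{eq:errors} and \eqref{eq:final},
\[
 F_+^T(X_+)_{tt}\equiv R_+:=\delta\cE_1^*+\delta^2(f^0+\cE_3^*)^\natural,\qquad
 \det F_+-1=c(t)+\delta\cE_2^*+(\partial_s\cE_4^*)^\natural
\]
for some function $c(t)$. Since $X_+-a$ is periodic, $\int_{\T}\det F_+\dd a=1$. So $-c$ is the spatial mean of the last two terms and obeys their bound. With \eqref{eq:graph} and Lemma~\ref{lem:leading} we obtain
\[
 \|R_+\|_{1/D_+}+\|\det F_+-1\|_{1/D_+,2}\le D^Ce^{-2L^4}+\ell^{-C}e^{-D}\le e^{-L^4}.
\]
This is (P2) at scale $L^2$.

It remains to prove (P3) and (iii). Put $\widehat F=F(I+\beta\,\zeta\otimes k)$. By \eqref{eq:Fplus}, \eqref{eq:final} and Lemma~\ref{lem:leading},
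\[
 \|F_+-\widehat F\|_{C^2_tL^\infty}\le D^C\ell+\ell^{-C}\delta^{1/2}\le D^C\ell .
\]
The matrices $\widehat F_t$, $\widehat F_{tt}$ and $\widehat F^{-1}$ are bounded by $D^C$. We may therefore replace $F_+$ by $\widehat F$ in $(F_+)_tF_+^{-1}$ and $(F_+)_{tt}F_+^{-1}$, with errors $O(D^C\ell)$. On the support of $\beta$, the matrices $F,F_t,F^{-1}$ differ from their values at $a=0$ by $O(D^C\ell)$. Hence \eqref{eq:laminate} and \eqref{eq:zeta} give
\begin{align*}
 M_+&=M+\beta(0)\,\chi\,b\otimes\kappa+O(D^C\ell),\\
 (F_+)_{tt}F_+^{-1}&=F_{tt}F^{-1}+\beta\,\chi\varpi\,\kappa\otimes\kappa+O(D^C\ell).
\end{align*}
The first line and \eqref{eq:beta} prove (iii). In the second, $\beta\ge-\ell$, and $0\le\chi\varpi|\kappa|^2\le D^C$ by (W1) and \eqref{eq:wave-size}. Therefore
\[
 (F_+)_{tt}F_+^{-1}\ge-(1-L^{-1}+D^{-1})I\ge-(1-L^{-2})I ,
\]
which is (P3) at scale $L^2$.
\end{proof}

\section{The initial wave and the induction}\label{sec:induction}

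Fix $L_0$ so large that Propositions~\ref{prop:succession} and~\ref{prop:step} and the bounds below hold for all $L\ge L_0$. Put $L_{j+1}=L_j^2$, and define $D_j,\ell_j,\delta_j$ by \eqref{eq:scales}.

We start from the shear flow
\[
 X_0(t,a)=a+\frac t{2\pi}\sin(2\pi a_2)\,(e_1+L_0^{-20}e_3).
\]
Its deformation is $I+t\cos(2\pi a_2)B$, where $B=(e_1+L_0^{-20}e_3)\otimes e_2$ and $B^2=0$. The determinant is one and the acceleration vanishes. So $X_0$ is a parent of scale $L_0$, with $R=0$ and central gradient $M_0=B$.

Let $\kappa_0=e_1+(1-t)e_2$, and let $b_0$ be the amplitude on $[0,1]$ with $b_0(1)=D_0^6e_2$. This is a wave over $B$. We take the activation time $t_0=0$ and $\gamma=\chi=1$. The component $y=b_0\cdot e_2$ satisfies
\[
 \varpi=2y/|\kappa_0|^2,\qquad y'=(1-t)\varpi .
\]
Hence $y$ does not change sign, and (W1) holds. Condition (W2) follows from $|B|\le2$, and (W3) is trivial. At $t=1$ the frame is $(e_1,e_2,e_3)$, with $\nu=1$ and $\eta=L_0^{-20}$, which gives (W4). The wave is therefore admissible at scale $L_0$.

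Suppose that $X_j$ is a parent of scale $L_j$ with central gradient $M_j$. Suppose also that $(\kappa_j,b_j)$ is a wave over $M_j$, admissible at scale $L_j$, with activation time $t_j$ and cutoff $\chi_j$. Proposition~\ref{prop:step} gives a parent $X_{j+1}=X_j+\bar\Xi_j+\Xi^\circ_j$ of scale $L_{j+1}$ with
\begin{equation}\label{eq:Mj}
 |M_{j+1}-M_j-\chi_j\,b_j\otimes\kappa_j|\le1/D_j .
\end{equation}
By \eqref{eq:M} and (W3), Proposition~\ref{prop:succession} applies and gives a wave over $M_{j+1}$ that is admissible at scale $L_{j+1}$. This defines the whole sequence. For $j\ge1$, \eqref{eq:vort} reads
\begin{equation}\label{eq:tj}
 D_{j-1}^{-3}\le1-t_j\le D_{j-1}^{-2},\qquad
 \kappa_j\cdot\omega(M_j)\ge D_{j-1}^5|\kappa_j|\quad\text{on }[t_j,1].
\end{equation}
In particular, the times $t_j$ increase strictly to $1$.

\section{The limit and the singular time}\label{sec:limit}

\subsection{The solution before time one}
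By Proposition~\ref{prop:step}, the maps $X_j$ converge in $C^2_tL^\infty$ on $[0,1]\times\T$ to a continuous odd map $X$. For each $m$,
\[
 \sum_j\|\bar\Xi_j\|_{C^2_tC^m}\le C_m\sum_j\delta_j\ell_j^{-2m}<\infty ,
\]
with $C_m$ depending only on $m$. Only finitely many of the $\Xi^\circ_j$ are nonzero on a set of the form
\begin{equation}\label{eq:sets}
 [0,t']\times\T\quad(t'<1)\qquad\text{or}\qquad[0,1]\times\{|a|\ge r_0\}\quad(r_0>0).
\end{equation}
Hence $X_j\to X$ in $C^2_tC^m$ on each of these sets, for every $m$.

From now on $F=\nabla X$. By (P2), the limit solves \eqref{eq:lagr} for $t<1$. Each $X(t,\cdot)$, $t<1$, is a local diffeomorphism of $\T$, hence a covering. Its degree is one, so it is a diffeomorphism. Let $A(t,\cdot)$ be its inverse, and put $u=X_t\circ A$.

The field $u$ is odd, and $C^1$ in time with values in $C^\infty$. It is divergence free because $\det F=1$. If $F^TX_{tt}=-\nabla_a\tilde p$, then $u$ solves \eqref{eq:euler} with $p=\tilde p\circ A$. The equation $\partial_tu=-\PP((u\cdot\nabla)u)$ shows that $u$ is smooth on $[0,1)\times\T$. By uniqueness, $u$ agrees on $[0,1)$ with the maximal solution from $u_0=u(0)$. Since $X_t$ and $X_{tt}$ are bounded, so are $u$ and $\nabla p$.

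\subsection{The vorticity at the origin}
The origin is a fixed particle, so $\nabla u(t,0)=\lim_iM_i(t)$ for $t<1$. Let $j\ge1$ and $t_j\le t<t_{j+1}$. Then $\chi_i(t)=0$ for $i>j$, and \eqref{eq:Mj} gives
\[
 |\nabla u(t,0)-M_j-\chi_j\,b_j\otimes\kappa_j|\le\sum_{i\ge j}D_i^{-1}\le1 .
\]
The vector $\omega(b_j\otimes\kappa_j)=\kappa_j\times b_j$ is orthogonal to $\kappa_j$. Taking the component of the vorticity along $\kappa_j$ and using \eqref{eq:tj}, we find
\[
 |\curl u(t,0)|\ge D_{j-1}^5-2 .
\]
The right side increases with $j$, so this bound holds on all of $[t_j,1)$. Thus $|\curl u(t,0)|\to\infty$ as $t\uparrow1$, and the lifespan is $T_*=1$. Moreover
\[
 \int_0^1|\curl u(t,0)|\dd t\ge D_{j-1}^{-3}(D_{j-1}^5-2)\qquad\text{for every }j\ge1 .
\]
This integral is therefore infinite, and so are the two integrals in Theorem~\ref{thm:main}.

\subsection{Convergence away from the origin}
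Let $K\subset\T\setminus\{0\}$ be compact. The map $X$ is uniformly continuous and $X(t,0)=0$. So there is $r_0>0$ with $|A(t,x)|\ge r_0$ for all $x\in K$ and $t<1$. On $[0,1]\times\{|a|\ge r_0\}$, every label derivative of $X$, $X_t$, $X_{tt}$ and $F^{-1}=\adj F$ is continuous, by the convergence on the sets \eqref{eq:sets}. We have
\[
 \nabla A=F^{-1}\circ A,\qquad \partial_tA=-(F^{-1}X_t)\circ A,\qquad
 \partial_tu=(X_{tt}-F_tF^{-1}X_t)\circ A .
\]
The second identity shows that $A(t,\cdot)$ converges uniformly on $K$ as $t\uparrow1$. By the chain rule, every spatial derivative of $u$ or $\partial_tu$ has the form $h(t,A(t,x))$, where $h$ is continuous on the compact set $[0,1]\times\{|a|\ge r_0\}$. It therefore converges uniformly on $K$. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}
\bibitem{AB} L.~Alp\"oge and T.~Buckmaster, \emph{Blowup for the Euler equations with smooth forcing}, preprint (2026).
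\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster and M.~P.~Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772 (2026).
\bibitem{AM} D.~G.~Andrews and M.~E.~McIntyre, \emph{An exact theory of nonlinear waves on a Lagrangian-mean flow}, J. Fluid Mech. \textbf{89} (1978), 609--646.
\bibitem{BKM} J.~T.~Beale, T.~Kato and A.~Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. \textbf{94} (1984), 61--66.
\bibitem{Brenier} Y.~Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. \textbf{2} (1989), 225--255.
\bibitem{ChenHou} J.~Chen and T.~Y.~Hou, \emph{Singularity formation in 3D Euler equations with smooth initial data and boundary}, Proc. Natl. Acad. Sci. USA \textbf{122} (2025), e2500940122.
\bibitem{CMZ} D.~C\'ordoba and L.~Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495 (2023).
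\bibitem{CMZZ} D.~C\'ordoba, L.~Mart\'inez-Zoroa and F.~Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, Ann. PDE \textbf{11} (2025), 19.
\bibitem{CC} A.~D.~D.~Craik and W.~O.~Criminale, \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London Ser. A \textbf{406} (1986), 13--26.
\bibitem{EM} D.~G.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.
\bibitem{Elgindi} T.~M.~Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. \textbf{194} (2021), 647--727.
\bibitem{LeiRen} Z.~Lei and X.~Ren, \emph{A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing}, arXiv:2611.41379 (2026).
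\bibitem{Neishtadt} A.~I.~Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. \textbf{48} (1984), 133--139.
\bibitem{OpenAI} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint (2026).
\bibitem{SWZ} F.~Shao, D.~Wei and Z.~Zhang, \emph{Finite-time blow-up for axisymmetric Euler equations with swirl}, arXiv:2612.10322 (2026).
\bibitem{Zheng} F.~Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509 (2026).
\end{thebibliography}

\end{document}
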